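\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem*{heurthm}{Heuristic Theorem}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Slack and optimal Lipschitz homeomorphisms]{The slack of a Lipschitz map and the space of optimal homeomorphisms between hyperbolic surfaces}
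\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Homeomorphisms of least Lipschitz constant between closed hyperbolic surfaces are far from unique. We describe how they fit together. The tool is the \emph{slack} of a Lipschitz map, a quadratic form whose conformal class behaves like a Beltrami coefficient: it determines the map, and it can be prescribed. We deduce that every Lipschitz homeomorphism embeds in a canonical flow with no loss in the constants. For an optimal homeomorphism this flow runs along a Thurston geodesic. We then prove that any two homotopic optimal homeomorphisms are isotopic through optimal homeomorphisms, and that those whose slack is almost everywhere nondegenerate form a contractible space.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $S$ be a closed oriented surface of genus at least $2$. Much of the classical theory of its Teichm\"uller space $\T(S)$ rests on the fact that a quasiconformal map is encoded by its Beltrami coefficient. The coefficient determines the map and may be chosen freely \cite{AB}. Shrinking it factors the map with no loss of dilatation, produces a Teichm\"uller geodesic when the map is extremal, and underlies the contractibility of $\mathrm{Diff}_0(S)$ \cite{EE}.

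Thurston's hyperbolic version of the theory uses Lipschitz constants in place of dilatations \cite{Thu}. The distance $d(X,Y)$ between $X,Y\in\T(S)$ is the logarithm of the least Lipschitz constant of a map $X\to Y$ respecting the markings. Maps attaining it are called {\bf tight}. Tight homeomorphisms exist, and all tight maps stretch a common {\bf tension lamination} $\lambda$ by the full constant. Away from $\lambda$ they are very flexible. Calderon and Tao \cite{CT} recently investigated this flexibility, and determined the coarse shapes that $X\setminus\lambda$ and $Y\setminus\lambda$ can have.

This paper is about the maps themselves, and about the space they form. Given an $L$-Lipschitz map $f:X\to Y$, we define its {\bf $L$-slack} (or just its slack) to be
\[
k_f=g_X-L^{-2}f^*g_Y .
\]
This is a measurable field of positive semidefinite forms on $X$. It degenerates exactly in the directions that $f$ stretches by $L$.

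\begin{heurthm}
The conformal class of the slack is the Beltrami coefficient of the Lipschitz theory. In particular, every tight homeomorphism flows along a geodesic of its own, and tight homeomorphisms are essentially unique up to a contractible choice.
\end{heurthm}

Theorems \ref{main:slack}, \ref{main:flow} and \ref{main:contract} make this precise. Throughout, hyperbolic surfaces are closed and homeomorphisms preserve orientation.

\subsection{Prescribing the slack}
A measurable conformal structure is {\bf bounded} if its Beltrami coefficient has essential supremum less than $1$. The phrase ``a multiple of'' always allows the factor to be a measurable function. Our first result is a measurable Riemann mapping theorem for Lipschitz maps.

\begin{maintheorem}\label{main:slack}
Fix $L>1$.
\begin{enumerate}
\item Let $f_1:X\to Y_1$ and $f_2:X\to Y_2$ be $L$-Lipschitz homeomorphisms of hyperbolic surfaces. If $k_{f_2}$ is a multiple of $k_{f_1}$, then $f_2\circ f_1^{-1}$ is an isometry.
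\item Let $c$ be a bounded conformal structure on a hyperbolic surface $Y$. There are a hyperbolic surface $X$ and a quasiconformal $L$-Lipschitz homeomorphism $f:X\to Y$ whose slack is a multiple of a metric in the class $f^*c$. The pair $(X,f)$ is unique up to isometry.
\item The assignment $c\mapsto(X,f)$ restricts to a bijection from smooth conformal structures on $Y$ to isometry classes of pairs in which $f$ is a diffeomorphism with $\|df\|<L$.
\end{enumerate}
\end{maintheorem}

Part (1) applies to tight maps. A tight homeomorphism out of $X$, together with its target, is thus determined by its Lipschitz constant and the (possibly degenerate) conformal structure that its slack defines on $X\setminus\lambda$.

\subsection{Flows}
Holding the conformal class fixed while lowering $L$ factors a map. No regularity beyond the Lipschitz condition is needed.

\begin{maintheorem}\label{main:flow}
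Let $f:X\to Y$ be an $L$-Lipschitz homeomorphism, with $L=e^T>1$. There are a continuous path $(X_t)_{0\le t\le T}$ from $X$ to $Y$ and a continuous family of homeomorphisms $f_{s,t}:X_s\to X_t$, for $s\le t$, such that:
\begin{enumerate}
\item $f_{0,T}=f$ and $f_{s,t}\circ f_{r,s}=f_{r,t}$.
\item $f_{s,t}$ is $e^{t-s}$-Lipschitz.
\item The $e^t$-slack of $f_{0,t}$ is a multiple of the $L$-slack of $f$.
\end{enumerate}
These properties determine the surfaces and the maps up to isometry.
\end{maintheorem}

Following \cite{CT}, a map between surfaces with geodesic boundary is {\bf boundary-tight} if it stretches the boundary onto the boundary affinely by its Lipschitz constant.

\begin{maincor}\label{main:geodesic}
If $f$ is tight with tension lamination $\lambda$, then $(X_t)$ is a unit speed Thurston geodesic. Each $f_{s,t}$ is tight, and induces a boundary-tight homeomorphism $X_s\setminus\lambda\to X_t\setminus\lambda$.
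\end{maincor}

Two known families of geodesics are special cases. Thurston's stretch maps satisfy (3), because they are isometric on the central part of each ideal triangle and their slack has rank one in the spikes. The piecewise harmonic stretch maps of Pan and Wolf \cite{PW1} satisfy it because they rescale a Hopf differential. Theorem \ref{main:flow} therefore recovers both kinds of stretch path from the corresponding maps.

\subsection{The space of tight homeomorphisms}
Let $\cH_L(X,Y)$ be the set of $L$-Lipschitz homeomorphisms $X\to Y$ respecting the markings. For $L=e^{d(X,Y)}$ these are the tight homeomorphisms, and the next result serves as a replacement for Teichm\"uller's uniqueness theorem.

\begin{maintheorem}\label{main:contract}
Let $X,Y\in\T(S)$, and let $L\ge e^{d(X,Y)}$ with $L>1$.
\begin{enumerate}
\item Any two elements of $\cH_L(X,Y)$ are isotopic through elements of $\cH_L(X,Y)$. In fact, the identity map of $\cH_L(X,Y)$, from the $W^{1,2}$ topology to the uniform topology, is null-homotopic.
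\item The set of $f\in\cH_L(X,Y)$ with $\|df\|<L$ almost everywhere is nonempty and contractible in the $W^{1,2}$ topology.
\item If $L>e^{d(X,Y)}$, the set of diffeomorphisms $f\in\cH_L(X,Y)$ with $\|df\|<L$ everywhere is nonempty and contractible in the $C^\infty$ topology.
\end{enumerate}
\end{maintheorem}

Part (3) is a quantitative Earle--Eells theorem: every nonempty open sublevel set of the Lipschitz constant, in a homotopy class of diffeomorphisms, is contractible.

\begin{remark}
We leave some questions open. We do not prove that all of $\cH_L(X,Y)$ is contractible in a single topology. We do not characterize the degenerate conformal structures that occur as slacks of tight maps. For nonsmooth $c$, we do not claim that the factor in Theorem \ref{main:slack}(2) is almost everywhere nonzero. Surfaces with cusps are not treated.
\end{remark}

\subsection{Context}
Tight maps have been built by explicit hyperbolic geometry \cite{Thu,CT}, by Lipschitz extension \cite{GK}, and as limits of solutions to variational problems \cite{DU,PW1}. Pan and Wolf showed that the union of the geodesics from $X$ to $Y$ is a contractible subset of $\T(S)$ \cite{PW2}; Theorem \ref{main:contract} concerns the infinite-dimensional space of maps. The space of \emph{all} $L$-Lipschitz maps in a homotopy class is contracted by geodesic homotopies, but these destroy injectivity. For curves of bounded length, the passage from homotopies to isotopies is due to Chambers and Liokumovich \cite{CL}.

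In terms of $c$, Theorem \ref{main:slack}(2) asks for a hyperbolic metric whose $(2,0)$-part is $L^{-2}$ times that of $g_Y$. When this quadratic differential is holomorphic, existence and uniqueness follow from the harmonic maps parametrization of $\T(S)$ \cite{Sam,Wol}. The Lipschitz bound in that case is due to Deroin and Tholozan \cite{DT}, and Tholozan \cite{Tho} proved that the resulting surfaces $X$ fill out the ball $d(X,Y)<\log L$. This accounts for a finite-dimensional family of maps. To reach all of them one has to give up holomorphicity.

Our uniqueness statements come from an integral inequality which reformulates the minimizing property of minimal Lagrangian maps found by Trapani and Valli \cite{TV}; see also \cite{BMS}. The contraction in Theorem \ref{main:contract} uses Tholozan's maps and their limits. These limits were introduced and studied by Pan and Wolf \cite{PW1}, who proved that they single out a unique geodesic. We need the maps themselves to vary continuously, and give an independent proof of this.

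\subsection{Outline of paper}
Section \ref{sec:background} collects background. In Section \ref{sec:rigidity} we prove the integral inequality and deduce rigidity and stability statements. In Section \ref{sec:prescribe} we solve a curvature equation and use stability to pass to measurable data, proving Theorem \ref{main:slack}. Theorem \ref{main:flow} is proved in Section \ref{sec:flows}. Section \ref{sec:harmonic} constructs a continuous family of preferred homeomorphisms. In Section \ref{sec:contract} we prove Theorem \ref{main:contract} by replacing longer and longer initial pieces of the flow of $f$ with members of that family.

\section{Sobolev homeomorphisms and tight maps}\label{sec:background}

We first fix conventions about convergence (Section \ref{subsec:conv}), then record a formula comparing homotopic maps (Section \ref{subsec:displace}) and two results of Gu\'eritaud and Kassel (Section \ref{subsec:tight}).

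\subsection{Convergence}\label{subsec:conv}
All surfaces are marked by $S$ and all maps respect markings; an unmarked surface is marked by the homeomorphism under discussion. Every hyperbolic surface has area $A=2\pi|\chi(S)|$. A {\bf form} is a measurable field of symmetric bilinear forms. For a form $h\ge0$ we write $J(h)=\sqrt{\det h}$, which is a density. The energy of a $W^{1,2}$ map $u:\Sigma\to X$ from a Riemann surface with conformal metric $k$ is
\[
E(u)=\tfrac12\int_\Sigma\tr_k(u^*g_X)\,J(k).
\]

When $X_n\to X$ in $\T(S)$, we identify $X_n$ with $X$ by diffeomorphisms under which the metrics converge smoothly. Two such choices differ by diffeomorphisms tending smoothly to the identity, so it makes sense to speak of convergence of maps to or from $X_n$. Maps converge {\bf strongly} if they converge uniformly and in $W^{1,2}$. It is equivalent that they converge uniformly and their energies converge to the energy of the limit.

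\begin{theorem}[\cite{IKO,IO}]\label{thm:IO}
Every $W^{1,2}$ homeomorphism between closed oriented Riemannian surfaces is a strong limit of diffeomorphisms.
\end{theorem}

In particular, if $u:\Sigma\to X$ is such a homeomorphism, then $J(u^*g_X)$ is the pullback of the area measure of $X$. It has total mass $A$ and full support.

\begin{lemma}[Compactness]\label{lem:compact}
Let $u_n:\Sigma\to X_n$ be $W^{1,2}$ homeomorphisms of bounded energy. Along a subsequence, $X_n\to X$ and $u_n\to u$ uniformly and weakly in $W^{1,2}$. If $u_n^*g_{X_n}$ converges in measure to a form $g$ on a measurable set, then $u^*g_X\le g$ almost everywhere on that set.
\end{lemma}

\begin{proof}
If a simple closed curve is the core of an annulus of modulus $M$ in $\Sigma$, the length--area inequality bounds the square of its length on $X_n$ by $2E(u_n)/M$. Applying this to a filling family shows that $(X_n)$ is precompact. By the Courant--Lebesgue lemma, for small $\delta$ each point of $\Sigma$ is the center of a disk of radius between $\delta$ and $\sqrt\delta$ whose boundary has image of length $O(|\log\delta|^{-1/2})$. The image of this disk is a disk with short boundary in a surface of positive genus, so it is small. Hence the $u_n$ are equicontinuous. The last statement follows from Egorov's theorem and the weak lower semicontinuity of $\int_B|du(\xi)|^2$, for measurable sets $B$ and vector fields $\xi$.
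\end{proof}

\begin{lemma}[Factors and composites]\label{lem:strong}
Let $u_n:\Sigma\to X_n$ and $u:\Sigma\to X$ be $W^{1,2}$ homeomorphisms, let $v_n:X_n\to Y$ be $C$-Lipschitz, and suppose that $u_n\to u$ and $v_n\to v$ uniformly.
\begin{enumerate}
\item If $u_n^*g_{X_n}\to u^*g_X$ and $(v_nu_n)^*g_Y\to(vu)^*g_Y$ in $L^1$, then $v_n\to v$ strongly.
\item If the $u_n$ are uniformly Lipschitz, $u_n\to u$ and $v_n\to v$ strongly, and $J(u^*g_X)>0$ almost everywhere, then $v_nu_n\to vu$ strongly.
\end{enumerate}
\end{lemma}

\begin{proof}
The $u$-preimage of a null set has zero $J(u^*g_X)$-measure. So the chain rule for $vu$ holds almost everywhere on $\{J(u^*g_X)>0\}$, and likewise for $v_nu_n$.

For (1), put $Q(g,h)=J(g)\tr_gh$, and $Q(g,h)=0$ when $g$ is degenerate. On the cone $0\le h\le C^2g$ this function is continuous and homogeneous of degree one. A change of variables gives $2E(v)=\int Q(u^*g_X,(vu)^*g_Y)$, and likewise for $v_n$. Hence $E(v_n)\to E(v)$.

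For (2), the preimage under $u_n$ of a set of area $a$ has measure at most $a/\delta$ plus the measure of the set where the Jacobian of $u_n$ is less than $\delta$. So small sets have small preimages, uniformly for large $n$. By Lusin's theorem $dv_n\circ u_n\to dv\circ u$ in measure. The uniformly bounded derivatives $d(v_nu_n)$ therefore converge in measure to $d(vu)$.
\end{proof}

\subsection{Displacement}\label{subsec:displace}
Let $F,G$ be maps from a surface to a hyperbolic surface $Z$, with $F$ smooth and $G$ Lipschitz. Choose lifts that are equivariant for the same isomorphism of fundamental groups. The {\bf displacement} is the section $V$ of $F^*TZ$ with $\widetilde G=\exp_{\widetilde F}V$, and we write $\rho=|V|$. At a point where $G$ is differentiable, choose an orthonormal frame $e,n$ with $V=\rho e$ and extend it by parallel transport along $s\mapsto\exp(sV)$. Solving the Jacobi equation gives, for each tangent vector $\xi$,
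\begin{equation}\label{eq:jacobi}
\begin{aligned}
\langle\nabla_\xi V,e\rangle&=\langle dG\,\xi,e\rangle-\langle dF\,\xi,e\rangle,\\
\langle\nabla_\xi V,n\rangle&=q\,\langle dG\,\xi,n\rangle-(1+\Theta(\rho))\langle dF\,\xi,n\rangle .
\end{aligned}
\end{equation}
Here $q=\rho/\sinh\rho\in(0,1]$ and $\Theta(\rho)=\rho\coth\rho-1$, both extended continuously to $\rho=0$. Note that $\Theta(\rho)>0$ for $\rho>0$.

\subsection{Tight maps}\label{subsec:tight}
A complete geodesic is {\bf taut} for an $\ell$-Lipschitz map if the lifted map multiplies all distances along its lifts by $\ell$. We use the following cases of \cite[Theorems 1.3 and 1.6]{GK}.

\begin{theorem}\label{thm:GK}
Let $X,Z\in\T(S)$.
\begin{enumerate}
\item Suppose $\ell=e^{d(X,Z)}>1$. There is a nonempty geodesic lamination $\lambda\subset X$ whose leaves are taut for every tight map. There is also a tight map whose local Lipschitz constant is less than $\ell$ at every point outside $\lambda$.
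\item For $\ell\ge1$, every equivariant $\ell$-Lipschitz map from a nonempty invariant subset of $\widetilde X$ to $\widetilde Z$ has an equivariant $\ell$-Lipschitz extension to $\widetilde X$.
\end{enumerate}
\end{theorem}

Recall also that a geodesic lamination has zero area and finitely many minimal sublaminations, and that a geodesic segment contained in it lies in a leaf.

\section{An inequality for pairs of hyperbolic metrics}\label{sec:rigidity}

In this section we show that the difference of two distinct hyperbolic metrics cannot be semidefinite at every point, even if its sign is allowed to vary (Section \ref{subsec:ineq}). The same argument gives a stability estimate (Section \ref{subsec:stable}).

\subsection{The inequality}\label{subsec:ineq}
For forms $h,h'\ge0$, define the density
\[
D(h,h')=\sqrt{(J(h)+J(h'))^2-\det(h-h')}-J(h)-J(h').
\]
In coordinates the radicand equals $\tr(\adj(h)h')+2J(h)J(h')$, so it is nonnegative. Clearly $D\le0$ wherever $h-h'$ is semidefinite. If $h=\mathrm{diag}(a_1^2,a_2^2)$ and $h'=\mathrm{diag}(b_1^2,b_2^2)$ with $a_i,b_i\ge0$, the radicand is $(a_1b_2+a_2b_1)^2$, and so
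\begin{equation}\label{eq:Ddiag}
D(h,h')=-(a_1-b_1)(a_2-b_2).
\end{equation}
The function $D$ is continuous and homogeneous of degree one. Hence for each $\varepsilon>0$ there is $C_\varepsilon$ with $|D(P)-D(P')|\le\varepsilon|P|+C_\varepsilon|P-P'|$ for all pairs $P,P'$. It follows that $\int D$ is uniformly continuous on bounded subsets of $L^1$.

\begin{proposition}[Main inequality]\label{prop:ineq}
Let $u:\Sigma\to X$ and $u':\Sigma\to X'$ be $W^{1,2}$ homeomorphisms onto hyperbolic surfaces. Then
\[
\int_\Sigma D(u^*g_X,u'^*g_{X'})\ge0,
\]
with equality only if $u'\circ u^{-1}$ is an isometry.
\end{proposition}

\begin{proof}
By the theorem of Labourie and Schoen \cite{Lab,Sch} there is a minimal Lagrangian diffeomorphism $m:X\to X'$. This means that $m^*g_{X'}=g_X(b\,\cdot,b\,\cdot)$, where $b$ is self-adjoint and positive, $\det b=1$, and $d^\nabla b=0$. The last condition says that the Levi-Civita connection of $m^*g_{X'}$ is $b^{-1}\nabla b$. Thus $R=dm\circ b^{-1}$ is a parallel isometry $TX\to m^*TX'$. Let $\beta>0$ be a lower bound for the eigenvalues of $b$.

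Suppose first that $u$ and $u'$ are diffeomorphisms. Let $\sigma_1,\sigma_2$ be the singular values of the differential of $G=u'\circ u^{-1}$, and let $V$ be the displacement from $m$ to $G$. Apply \eqref{eq:jacobi} to $\xi_1=R^{-1}e$ and $\xi_2=R^{-1}n$:
\begin{align*}
\dv(R^{-1}V)&=\langle dG\,\xi_1,e\rangle+q\langle dG\,\xi_2,n\rangle-\tr b-\Theta(\rho)\langle b\xi_2,\xi_2\rangle\\
&\le\sigma_1+\sigma_2-\tr b-\beta\,\Theta(\rho).
\end{align*}
Here we used that the absolute values of the diagonal entries of a matrix sum to at most the sum of its singular values. By \eqref{eq:Ddiag} and $\int\sigma_1\sigma_2\,dA=A$, we have $\int D=\int_X(\sigma_1+\sigma_2-2)\,dA$. Integrating the inequality above gives
\[
\int_\Sigma D(u^*g_X,u'^*g_{X'})\ge\int_X(\tr b-2)\,dA+\beta\int_X\Theta(\rho)\,dA .
\]
By Theorem \ref{thm:IO} this persists for $W^{1,2}$ homeomorphisms: $m$ stays fixed, the pulled back forms converge in $L^1$, and $\rho$ converges uniformly. Since $\det b=1$, both terms on the right are nonnegative. If both vanish, then $m$ is an isometry and $G=m$.
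\end{proof}

\begin{corollary}[Rigidity]\label{cor:rigid}
If $u^*g_X-u'^*g_{X'}$ is positive or negative semidefinite at almost every point, then $u'\circ u^{-1}$ is an isometry.
\end{corollary}

\subsection{Stability}\label{subsec:stable}
The next estimate lets us take limits of nonlinear expressions in first derivatives.

\begin{lemma}[Stability]\label{lem:stable}
Let $h,k\ge0$ be integrable forms on $\Sigma$, let $\varphi_n\ge0$ be measurable, and let $u_n:\Sigma\to X_n$ be $W^{1,2}$ homeomorphisms of bounded energy. Suppose that $u_n^*g_{X_n}-(h+\varphi_nk)\to0$ in $L^1$. If $B$ is the set where $k$ is positive definite, then
\[
\int_B\frac{(\varphi_n-\varphi_m)^2}{\tr_k\big(2h+(\varphi_n+\varphi_m)k\big)}\,J(k)\longrightarrow0\qquad\text{as }n,m\to\infty,
\]
where $0/0$ is read as $0$.
\end{lemma}

\begin{proof}
The density $D_{nm}=D(h+\varphi_nk,h+\varphi_mk)$ is nonpositive. By Proposition \ref{prop:ineq} and uniform continuity, $\liminf\int D_{nm}\ge0$. Hence $\int|D_{nm}|\to0$. At a point of $B$, let $h_1,h_2$ be the eigenvalues of $h$ relative to $k$. By \eqref{eq:Ddiag},
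\[
|D_{nm}|=\frac{(\varphi_n-\varphi_m)^2}{\prod_{i=1,2}\big(\sqrt{h_i+\varphi_n}+\sqrt{h_i+\varphi_m}\big)}\,J(k).
\]
The denominator is at most $\sum_i(2h_i+\varphi_n+\varphi_m)$.
\end{proof}

\section{Prescribing the slack}\label{sec:prescribe}

We now prove Theorem \ref{main:slack}. For smooth data, prescribing the slack amounts to a scalar elliptic equation that comes with its own barriers (Section \ref{subsec:smooth}). Lemma \ref{lem:stable} then extends the solution to data of finite energy (Section \ref{subsec:rough}).

\subsection{A curvature equation}\label{subsec:smooth}
Write $K(h)$ for Gaussian curvature. The metrics $h$ and $k$ below need not be conformal to each other.

\begin{proposition}[Constant curvature along a ray of metrics]\label{prop:pde}
Let $h,k$ be smooth Riemannian metrics on $S$, and suppose $K(h)\le-\kappa<0$ for a constant $\kappa$. There is a unique smooth $\varphi\ge0$ with $K(h+\varphi k)=-\kappa$. It depends continuously on $(h,k,\kappa)$ in the $C^\infty$ topology. Moreover, $\varphi>0$ if $K(h)<-\kappa$, and $\varphi\le1$ if $K(h+k)\ge-\kappa$.
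\end{proposition}

\begin{proof}
Uniqueness follows from Corollary \ref{cor:rigid} after rescaling. For existence we use sub- and supersolutions, as in \cite{AC}.

In coordinates, the second order part of $K(g)\det g$ is $-\frac12(\partial_y^2g_{11}-2\partial_x\partial_yg_{12}+\partial_x^2g_{22})$, and the rest is quadratic in the first derivatives of $g$. Taking $g=h+\varphi k$ and coordinates isothermal for $k$, we find
\[
K(g)+\kappa=\frac{\det k}{2\det g}\Big(P(x,\varphi,d\varphi)-\Delta_k\varphi\Big),
\]
where $P(x,t,p)$ is smooth for $t\ge0$ and is a polynomial of degree at most two in $p$. For constant $t\to\infty$ we have $K(h+tk)=t^{-1}K(k+h/t)\to0$. So we may choose $M>0$ with $K(h+Mk)\ge-\kappa$, and we take $M=1$ if possible. Evaluating the formula on constants gives
\[
P(x,0,0)\le0\le P(x,M,0).
\]

Let $\bar\varphi$ be the truncation of $\varphi$ to $[0,M]$, and let $\chi_N$ be the radial retraction onto covectors of norm at most $N$. The equation
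\[
\Delta_k\varphi-\varphi=P(x,\bar\varphi,\chi_N(d\varphi))-\bar\varphi
\]
has bounded right side. Schauder's fixed point theorem in $C^1$ gives a solution $\varphi_N$, which is $C^2$ by elliptic regularity. At a negative minimum we would have $\Delta_k\varphi_N=\varphi_N+P(x,0,0)<0$, which is impossible. A maximum above $M$ is excluded in the same way. Thus
\[
0\le\varphi_N\le M\quad\text{and}\quad|\Delta_k\varphi_N|\le C(1+|d\varphi_N|^2),
\]
with $C>0$ independent of $N$.

These two inequalities bound $|d\varphi_N|$. If not, rescale isothermal coordinates at a maximum of $|d\varphi_N|$ so that the maximum becomes $1$. By interior $W^{2,p}$ estimates, a subsequence converges in $C^1_{\rm loc}$ to a bounded nonconstant $\psi\in W^{2,p}_{\rm loc}(\mathbb R^2)$ with $|\Delta\psi|\le C|d\psi|^2$. Then $e^{C\psi}$ is a bounded nonconstant subharmonic function on the plane, a contradiction.

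For large $N$, therefore, $\varphi=\varphi_N$ solves $\Delta_k\varphi=P(x,\varphi,d\varphi)$ and is smooth. If $K(h)<-\kappa$, then $P(x,0,0)<0$, so $\varphi$ cannot attain the minimum value $0$. All the bounds above, and the Schauder estimates that follow from them, are uniform along a convergent sequence of data. Continuity now follows from uniqueness.
\end{proof}

\subsection{Data of finite energy}\label{subsec:rough}

\begin{proposition}\label{prop:rough}
Let $\Sigma$ be a Riemann surface with smooth conformal metric $k$, let $w:\Sigma\to Y$ be a $W^{1,2}$ homeomorphism, and let $L>1$. Up to isometry, there is a unique $W^{1,2}$ homeomorphism $u:\Sigma\to X$ onto a hyperbolic surface such that
\[
u^*g_X=L^{-2}w^*g_Y+\varphi k
\]
for some measurable $\varphi$. We have $\varphi\ge0$, and $f=w\circ u^{-1}$ is $L$-Lipschitz. Moreover, $f$ is a strong limit of diffeomorphisms $X\to Y$ with Lipschitz constants at most $L+o(1)$.
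\end{proposition}

\begin{proof}
Uniqueness is Corollary \ref{cor:rigid}. Choose diffeomorphisms $w_n\to w$ converging strongly. The metrics $h_n=L^{-2}w_n^*g_Y$ have curvature $-L^2$ and converge in $L^1$ to $h=L^{-2}w^*g_Y$. Proposition \ref{prop:pde} gives hyperbolic metrics $g_n=h_n+\varphi_nk$ with $\varphi_n>0$. Since $\int\varphi_nJ(k)\le\int J(g_n)=A$, they are bounded in $L^1$. By Lemma \ref{lem:stable} and the Cauchy--Schwarz inequality, $\varphi_n$ converges in $L^1$ to some $\varphi\ge0$. So $g_n\to g=h+\varphi k$ in $L^1$, and $\int J(g)=A$.

Put $X_n=(\Sigma,g_n)$, let $u_n:\Sigma\to X_n$ be the identity, and let $f_n=w_n\circ u_n^{-1}$. The maps $f_n$ are $L$-Lipschitz diffeomorphisms. By Lemma \ref{lem:compact} we may assume that $X_n\to X$ and that $u_n\to u$ and $f_n\to f$ uniformly. Then $f$ is $L$-Lipschitz and $f\circ u=w$. Since $w$ is injective, $u$ is a homeomorphism, and so is $f$. Furthermore,
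\[
h\le u^*g_X\le g,
\]
by the Lipschitz bound on $f$ and by Lemma \ref{lem:compact}. The densities $J(u^*g_X)\le J(g)$ both have mass $A$, so they agree. This forces $u^*g_X=g$ where $g$ is nondegenerate. Where $g$ is degenerate we have $\varphi=0$, and the displayed inequalities give the same conclusion. Finally, $f_n\to f$ strongly by Lemma \ref{lem:strong}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:slack}]
In (1), $f_1^*g_{Y_1}-f_2^*g_{Y_2}$ is a multiple of the semidefinite form $k_{f_1}$, so Corollary \ref{cor:rigid} applies.

For (2), the measurable Riemann mapping theorem \cite{AB} gives a Riemann surface $\Sigma$ and a quasiconformal map $w:\Sigma\to Y$ such that $w^*c$ is the conformal structure of $\Sigma$. Let $u$ and $f$ be as in Proposition \ref{prop:rough}. Adding $\varphi k$ does not increase the dilatation of a form, so $u$ is quasiconformal, and hence so is $f$. We have $u^*k_f=\varphi k$, as required. If $f'$ is another solution, then $f'^{-1}\circ w$ is quasiconformal and satisfies the equation of Proposition \ref{prop:rough}. It therefore agrees with $u$ up to isometry.

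If $c$ is smooth, then $w$ is a diffeomorphism and Proposition \ref{prop:pde} gives a smooth solution with $\varphi>0$. So $f$ is a diffeomorphism with $\|df\|<L$, and $c$ is the conformal class of $f_*k_f$. Conversely, any diffeomorphism $f$ with $\|df\|<L$ is the solution for the smooth conformal class of $f_*k_f$. This proves (3).
\end{proof}

We will also need the following by-product.

\begin{corollary}[Smoothing]\label{cor:smooth}
Every $L$-Lipschitz homeomorphism $f:X\to Y$ is a strong limit of diffeomorphisms $f_n:X\to Y$ with $\|df_n\|<L_n$, where $L_n\downarrow L$.
\end{corollary}

\begin{proof}
For $L'>L$, the $L'$-slack of $f$ is comparable to $g_X$. Hence there is a quasiconformal map $u:\Sigma\to X$ from a Riemann surface which pulls it back to a conformal form. Then $u$ is the solution in Proposition \ref{prop:rough} for $w=f\circ u$ and the constant $L'$. So $f$ is a strong limit of diffeomorphisms with Lipschitz constants at most $L'+o(1)$. Now let $L'\downarrow L$ and diagonalize.
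\end{proof}

\section{Flows}\label{sec:flows}

We prove Theorem \ref{main:flow} first for diffeomorphisms (Section \ref{subsec:smoothflow}) and then in general, by showing that the construction survives strong limits (Section \ref{subsec:limitflow}).

Let $f:X\to Y$ be an $L$-Lipschitz homeomorphism and let $1\le\ell\le L$. A {\bf straight factorization} of $(f,L)$ at level $\ell$ is a factorization $f=v\circ u$ through a hyperbolic surface $X'$ in which $u$ is an $\ell$-Lipschitz homeomorphism, $v$ is $(L/\ell)$-Lipschitz, and the $\ell$-slack of $u$ is a multiple of the $L$-slack of $f$. With $h=L^{-2}f^*g_Y$ and $k=g_X-h$, the Lipschitz bounds give
\begin{equation}\label{eq:between}
h\le\ell^{-2}u^*g_{X'}\le h+k .
\end{equation}
The last condition then says that $\ell^{-2}u^*g_{X'}=h+\varphi k$ with $0\le\varphi\le1$. By Corollary \ref{cor:rigid}, there is at most one straight factorization at each level, up to isometry.

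\subsection{Diffeomorphisms}\label{subsec:smoothflow}

\begin{lemma}\label{lem:smoothflow}
Let $f$ be a diffeomorphism with $\|df\|<L$. Then $(f,L)$ has a straight factorization $f=v_\ell\circ u_\ell$ into diffeomorphisms at every level. It depends continuously on $(f,L,\ell)$ in the $C^\infty$ topology, and $u_{\ell'}\circ u_\ell^{-1}$ is $(\ell'/\ell)$-Lipschitz for $\ell\le\ell'$.
\end{lemma}

\begin{proof}
Here $h$ and $k$ are Riemannian metrics, with $K(h)=-L^2$ and $K(h+k)=-1$. Proposition \ref{prop:pde} gives metrics $\gamma_\ell=h+\varphi_\ell k$ of curvature $-\ell^2$ with $0\le\varphi_\ell\le1$. Let $u_\ell$ be the identity map from $X$ to $(X,\ell^2\gamma_\ell)$. For $\ell\le\ell'$, apply the proposition again with $\gamma_{\ell'}$ in place of $h$ and $\kappa=\ell^2$. By uniqueness the result is $\gamma_\ell$. Hence $\gamma_\ell\ge\gamma_{\ell'}$, which is the last assertion.
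\end{proof}

\subsection{Limits}\label{subsec:limitflow}

\begin{proposition}[Straight factorizations pass to limits]\label{prop:limit}
Let $f_n:X\to Y$ be $L_n$-Lipschitz homeomorphisms converging strongly to a homeomorphism $f$, with $L_n\to L$. Suppose $(f_n,L_n)$ has a straight factorization $v_n\circ u_n$ through $X_n$ at level $\ell_n$, and $\ell_n\to\ell$. Then $(f,L)$ has a straight factorization $v\circ u$ through some $X'$ at level $\ell$. We have $X_n\to X'$, and $u_n\to u$ and $v_n\to v$ uniformly. If $\|df\|<L$ almost everywhere, then $v_n\to v$ strongly.
\end{proposition}

\begin{proof}
By uniqueness we are free to pass to subsequences. So assume that $X_n$, $u_n$ and $v_n$ converge to $X'$, $u$ and $v$. Then $v\circ u=f$, the maps $u$ and $v$ are homeomorphisms with the required Lipschitz constants, and \eqref{eq:between} holds.

Write $\ell_n^{-2}u_n^*g_{X_n}=h_n+\varphi_nk_n$ with $0\le\varphi_n\le1$. Strong convergence gives $h_n\to h$ and $k_n\to k$ in $L^1$. Let $B$ be the set where $k$ is positive definite. Lemma \ref{lem:stable}, applied to $\ell^2h$ and $\ell^2k$, shows that $\varphi_n$ converges in measure on $B$ to some $\varphi$. By Lemma \ref{lem:compact},
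\[
\ell^{-2}u^*g_{X'}\le h+\varphi k\quad\text{on }B.
\]
The pulled back area measures $J(u_n^*g_{X_n})$ converge weakly to $J(u^*g_{X'})$ and have uniformly bounded densities. Their masses on $B$ therefore converge, so the two sides of the inequality have the same determinant almost everywhere on $B$. This gives equality where $\varphi>0$. Where $\varphi=0$, equality follows from \eqref{eq:between}.

Outside $B$ the form $k$ has rank at most one, and \eqref{eq:between} already forces $\ell^{-2}u^*g_{X'}-h$ to be a multiple of $k$. So the factorization is straight. If $B$ has full measure, then $u_n^*g_{X_n}\to u^*g_{X'}$ in $L^1$, and Lemma \ref{lem:strong}(1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:flow}]
Approximate $f$ as in Corollary \ref{cor:smooth}. By Lemma \ref{lem:smoothflow} and Proposition \ref{prop:limit}, $(f,L)$ has a straight factorization $v_\ell\circ u_\ell$ at every level, and $u_{\ell'}\circ u_\ell^{-1}$ is $(\ell'/\ell)$-Lipschitz for $\ell\le\ell'$. Let $X_t$ be the target of $u_{e^t}$, and set $f_{s,t}=u_{e^t}\circ u_{e^s}^{-1}$. Continuity follows from Proposition \ref{prop:limit} with $f_n=f$. Uniqueness of straight factorizations gives $u_1=\id$ and $u_L=f$, as well as the uniqueness asserted in the theorem.
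\end{proof}

\begin{proof}[Proof of Corollary \ref{main:geodesic}]
We have $d(X_s,X_t)\le t-s$ for all $s\le t$, and $d(X_0,X_T)=T$. The triangle inequality forces equality throughout. In the same way, $\widetilde f$ multiplies distances along a leaf of $\widetilde\lambda$ by $e^T$, so each $\widetilde f_{s,t}$ multiplies distances along the image of that leaf by exactly $e^{t-s}$.
\end{proof}

\section{Harmonic representatives}\label{sec:harmonic}

Fix $X\in\T(S)$. Let $\cR$ be the set of pairs $(Z,\ell)$ with $Z\in\T(S)$ and $\ell\ge e^{d(X,Z)}$, and let $\cR^\circ$ be the dense subset where the inequality is strict. The goal of this section is the following.

\begin{proposition}[A continuous family]\label{prop:section}
There is a strongly continuous family of $\ell$-Lipschitz homeomorphisms $F_{Z,\ell}:X\to Z$, for $(Z,\ell)\in\cR$, with $F_{X,\ell}=\id$. If $\ell>1$, then outside a closed null set $F_{Z,\ell}$ is a local diffeomorphism with $\|dF_{Z,\ell}\|<\ell$. On $\cR^\circ$ this null set is empty and the family is continuous in the $C^\infty$ topology.
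\end{proposition}

On $\cR^\circ$ we use Tholozan's construction \cite{Tho} (Section \ref{subsec:interior}). Section \ref{subsec:degenerate} describes the limits of these maps; compare \cite{PW1}. To see that the limit is unique, we show that competitors for the limiting problem give competitors for nearby ones (Section \ref{subsec:persist}) and then compare areas (Section \ref{subsec:unique}).

\subsection{Above the optimal constant}\label{subsec:interior}
Recall that the harmonic map $w_Z:\Sigma\to Z$ from a marked Riemann surface is a diffeomorphism \cite{Sam,SY} and depends smoothly on $\Sigma$ and $Z$. Its energy $E_Z(\Sigma)$ is a smooth proper function of $\Sigma\in\T(S)$, whose differential is a fixed nonzero multiple of the Hopf differential of $w_Z$ \cite{Tro}.

Let $(Z,\ell)\in\cR^\circ$. Composing with a tight map shows that $E_Z\le e^{2d(X,Z)}E_X$. So $\ell^2E_X-E_Z$ is positive and proper, and it has a minimum $\Sigma$. There the forms $w_X^*g_X$ and $\ell^{-2}w_Z^*g_Z$ have the same $(2,0)$-part, so their difference is conformal. By Proposition \ref{prop:pde} and Corollary \ref{cor:rigid}, the difference is positive definite. Thus
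\[
F=w_Z\circ w_X^{-1}:X\to Z
\]
is a diffeomorphism with $\|dF\|<\ell$, and it is harmonic for the conformal class of its own $\ell$-slack $k_F$.

For any $\ell$-Lipschitz map $G:X\to Z$, put $\cA(G)=\int_XJ(k_G)$. Let $\omega_F$ be the product of $J(k_F)$ and the least eigenvalue of $F^*g_Z$ relative to $k_F$. It is a positive density.

\begin{lemma}[Slack area is maximized]\label{lem:area}
If $G:X\to Z$ is $\ell$-Lipschitz and $\rho$ is the length of the displacement from $F$ to $G$, then
\[
\cA(G)+\int_X\Theta(\rho)\,\omega_F\cdot\ell^{-2}\le\cA(F).
\]
\end{lemma}

\begin{proof}
Write $F_e,F_n$ and $G_e,G_n$ for the components of $dF\,\xi$ and $dG\,\xi$. By \eqref{eq:jacobi},
\[
|dG\,\xi|^2-|dF\,\xi|^2-2\langle dF\,\xi,\nabla_\xi V\rangle=(G_e-F_e)^2+(G_n-qF_n)^2+(2\Theta(\rho)+1-q^2)F_n^2 .
\]
The right side is at least $2\Theta(\rho)F_n^2$. Sum over a $k_F$-orthonormal basis and integrate. The term containing $\nabla V$ integrates to zero because $F$ is harmonic. With energies computed in the class of $k_F$, we get $E(G)-E(F)\ge\int\Theta(\rho)\,\omega_F$. On the other hand, the inequality of arithmetic and geometric means gives $\cA(G)\le E(\id_X)-\ell^{-2}E(G)$, with equality for $G=F$.
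\end{proof}

Thus $F$ is the unique maximizer of $\cA$, and we call it $F_{Z,\ell}$. Clearly $F_{X,\ell}=\id$. The minimum $\Sigma$ is also unique, since it is the conformal class of $k_F$. The function $\ell^2E_X-E_Z$ is proper locally uniformly in $(Z,\ell)\in\cR^\circ$. So $\Sigma$ varies continuously, and $F_{Z,\ell}$ varies continuously in the $C^\infty$ topology.

\subsection{Approaching the optimal constant}\label{subsec:degenerate}
In this subsection and the next, $(Z_n,\ell_n)\in\cR^\circ$ converges to $(Z,\ell)$ with $\ell=e^{d(X,Z)}>1$. We suppose that the maps $F_n=F_{Z_n,\ell_n}$ converge uniformly to a map $F$, which is necessarily tight.

\begin{lemma}[Structure of limits]\label{lem:structure}
The taut geodesics of $F$ form a geodesic lamination $\Lambda$. On $X\setminus\Lambda$ the convergence $F_n\to F$ is locally smooth, and $F$ is a local diffeomorphism with $\|dF\|<\ell$. Moreover, $F$ is a homeomorphism.
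\end{lemma}

\begin{proof}
The union $\Lambda$ of the taut geodesics is closed, and it is nonempty by Theorem \ref{thm:GK}. Suppose two taut lines cross in $\widetilde X$. At the crossing, some pair of rays at angle $\theta\in(0,\pi)$ maps to a pair at angle $\theta'\ge\theta$. Points at distance $t$ along the original rays are $2t+2\log\sin(\theta/2)+o(1)$ apart. The Lipschitz bound gives $\sin(\theta'/2)\le\sin(\theta/2)^\ell$, which is absurd since $\ell>1$. So $\Lambda$ is a lamination.

\medskip\noindent\emph{Step 1: pointed limits.}
Let $w_n:\Sigma_n\to X$ and $w_n':\Sigma_n\to Z_n$ be the harmonic maps defining $F_n$. In a conformal coordinate, write
\begin{align*}
w_n^*g_X&=\Phi_ndz^2+\overline{\Phi}_nd\bar z^2+(H_n+|\Phi_n|^2/H_n)|dz|^2,\\
\ell_n^{-2}w_n'^*g_{Z_n}&=\Phi_ndz^2+\overline{\Phi}_nd\bar z^2+(H'_n+|\Phi_n|^2/H'_n)|dz|^2,
\end{align*}
where $H_n$ and $H_n'$ are the holomorphic energy densities. Positivity of the Jacobians and of the slack gives $|\Phi_n|<H_n'<H_n$. The Bochner formulas \cite{SY} read
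\begin{equation}\label{eq:bochner}
\Delta\log H_n=2\big(H_n-|\Phi_n|^2/H_n\big),\qquad\Delta\log H'_n=2\ell_n^2\big(H'_n-|\Phi_n|^2/H'_n\big).
\end{equation}
Hence the metric $H_n|dz|^2$ on $\widetilde\Sigma_n$ is complete, with curvature $-1+|\Phi_n|^2/H_n^2\in[-1,0]$. For this metric the holomorphic differential $\Phi_ndz^2$ is bounded, and both harmonic maps are uniformly Lipschitz.

Let $x_n\to x$ in $\widetilde X$, and base $\widetilde\Sigma_n$ at the preimage of $x_n$. By Cheeger--Gromov compactness and elliptic regularity, a subsequence of all these data converges smoothly on compact sets. The limit is a complete simply connected surface with base point $p$, carrying $|\Phi|\le H'\le H$ and harmonic maps $w,w'$ with $w(p)=x$ and $\widetilde F\circ w=w'$.

Where $\Phi\ne0$, the function $\psi=\log(H/|\Phi|)\ge0$ satisfies $\Delta\psi\le4H\psi$. By the strong maximum principle, either $H>|\Phi|$ everywhere or $H\equiv|\Phi|$. The functions $\log(H_n/H_n')\ge0$ have bounded Laplacian, so by Harnack's inequality $H'$ is either positive or identically zero. If it is positive, the same maximum principle applies to $\log(H'/|\Phi|)$. In summary, each of $w$ and $w'$ has a Jacobian that is either everywhere positive or identically zero.

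\medskip\noindent\emph{Step 2: convergence off $\Lambda$.}
Suppose $H\equiv|\Phi|$. By completeness the limit surface is $\mathbb C$ with differential $dz^2$, and $H'=H$. Both $w^*g_X$ and $\ell^{-2}w'^*g_Z$ then equal $4(d\operatorname{Re}z)^2$. So $w$ and $w'$ depend only on $\operatorname{Re}z$, and they parametrize complete geodesics with speeds $2$ and $2\ell$. Hence $x\in\widetilde\Lambda$.

Now let $x\notin\widetilde\Lambda$. Then $w$ is a local diffeomorphism, so along our subsequence $F_n\to F$ smoothly near $x$. As this applies to every subsequence and every sequence $x_n\to x$, the convergence is locally smooth on $X\setminus\Lambda$. If $H'(p)=H(p)$, then $\log(H/H')$ would have a minimum at $p$. But by \eqref{eq:bochner} its Laplacian there would be $2(1-\ell^2)(H-|\Phi|^2/H)<0$. So $H'(p)<H(p)$, which means that $\|dF\|<\ell$ at $x$. We also see that on $X\setminus\Lambda$ the map $F$ is harmonic for the conformal class of its slack.

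\medskip\noindent\emph{Step 3: injectivity.}
The lift $\widetilde F$ induces a homeomorphism of the circles at infinity. It therefore maps distinct leaves of $\widetilde\Lambda$ onto disjoint geodesics, and is injective on $\widetilde\Lambda$. Let $W$ be a component of $\widetilde X\setminus\widetilde\Lambda$. By Step 1, the Jacobian of $\widetilde F$ on $W$ is either positive or identically zero. A harmonic map of rank at most one on a connected domain has image in a geodesic \cite[Theorem 3]{Sam}. This is impossible here, since $W$ has at least two boundary leaves. So $F$ is a local diffeomorphism off $\Lambda$.

Finally, suppose $\widetilde F(x)=\widetilde F(y)$ with $x\notin\widetilde\Lambda$ and $y\neq x$. Take a small ball about $x$ that misses $y$. For large $n$, its image under $\widetilde F_n$ contains a fixed neighborhood of $\widetilde F(x)$, and so contains $\widetilde F_n(y)$. This contradicts the injectivity of $\widetilde F_n$.
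\end{proof}

Since $\Lambda$ has zero area, it follows that $F_n\to F$ strongly and $\cA(F_n)\to\cA(F)$.

\subsection{Competitors persist}\label{subsec:persist}
Let $\lambda$ be the lamination of Theorem \ref{thm:GK} for $(X,Z)$, and let $\Omega_\eta\subset X$ be the set of points at distance at least $\eta$ from $\lambda$. Recall that $Z_n$ is identified with $Z$. The difficulty in the next lemma is that two tight maps may differ by a slide along the leaves of $\lambda$.

\begin{lemma}\label{lem:persist}
Let $G:X\to Z$ be a tight map whose local Lipschitz constant is less than $\ell$ at every point outside $\lambda$. For each sufficiently small $\eta>0$ and all large $n$, there is an $\ell_n$-Lipschitz map $G_n:X\to Z_n$ whose lift agrees with $\widetilde G$ over $\Omega_\eta$.
\end{lemma}

\begin{proof}
We work in universal covers and omit tildes. The maps $F$ and $G$ send each oriented leaf of $\lambda$ onto the same oriented geodesic, with speed $\ell$. Let $\tau$ be the signed distance from $F$ to $G$ along that geodesic. This is a continuous function on the unit tangent bundle $T^1\lambda$, invariant under deck transformations and under the geodesic flow. In the quotient every leaf accumulates on one of finitely many minimal sets, so $\tau$ takes finitely many values. Extend it to an invariant, locally constant function with the same values on a closed neighborhood of $T^1\lambda$. By compactness we may take $\eta$ so small that this neighborhood contains the tangent vectors of every segment of length at least $1$ that stays within $\eta$ of $\lambda$. Then $\tau$ is constant along each such segment.

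Let $d_n$ be the distance of $Z_n$. There is $\sigma>0$ such that, for large $n$, the local Lipschitz constant of $G$ with respect to $d_n$ is at most $\ell_n-\sigma$ on $\Omega_{\eta/2}$. By Theorem \ref{thm:GK}(2), it suffices to prove that $d_n(Gx,Gy)\le\ell_nd(x,y)$ for all $x,y\in\Omega_\eta$.

Suppose this fails for a subsequence of $n$. A violating segment makes finitely many excursions from $\Omega_\eta$ that also leave $\Omega_{\eta/2}$, and $G$ is locally $\ell_n$-Lipschitz on the rest of it. So one of these excursions also violates the inequality. Call it $\gamma_n:[0,T_n]\to X$, parametrized with unit speed. It stays within $\eta$ of $\lambda$, and its initial piece of length $\eta/2$ lies in $\Omega_{\eta/2}$. Hence
\[
\ell_nT_n<d_n(G\gamma_n(0),G\gamma_n(T_n))\le(\ell_n+o(1))T_n-\sigma\eta/2,
\]
and $T_n\to\infty$. We may assume that $\tau$ has the same value $\tau_0$ along every $\gamma_n$.

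Let $\alpha_n$ be the oriented $d_n$-geodesic line from $G\gamma_n(0)$ through $G\gamma_n(T_n)$. Let $\pi_n$ be closest point projection to $\alpha_n$, viewed as a real function by using arc length from $G\gamma_n(0)$. Set
\[
a_n(t)=\pi_n(G\gamma_n(t))-\ell_nt,\qquad b_n(t)=\pi_n(F_n\gamma_n(t))-\ell_nt .
\]
Then $a_n(0)=0<a_n(T_n)$. The function $b_n$ is nonincreasing because $F_n$ is $\ell_n$-Lipschitz, and $a_n-b_n$ is uniformly bounded. It follows that $a_n$ and $b_n$ are uniformly bounded.

After applying deck transformations and passing to a subsequence, $\gamma_n$ converges to a ray $\gamma$ and $\alpha_n$ to a line $\alpha$, while $a_n\to a$ and $b_n\to b$ locally uniformly. Since $G$ is $\ell$-Lipschitz into $Z$, the function $a$ is nonincreasing. It satisfies $a(t)\le-\sigma\eta/2$ for $t\ge\eta/2$.

We claim that $a(t)-b(t)\to\tau_0$ as $t\to\infty$. By the Morse lemma, $G\gamma$ stays a bounded distance from $\alpha$. So given $t_j\to\infty$, we may translate and pass to a subsequence so that $\gamma(t_j+\cdot)$ and $\alpha$ converge to lines $\gamma_\infty$ and $\alpha_\infty$. Since $a$ has a finite limit, the projection of $G\gamma_\infty$ to $\alpha_\infty$ moves with speed $\ell$. Projection is strictly contracting away from $\alpha_\infty$, so $G\gamma_\infty$ runs along $\alpha_\infty$ with speed $\ell$. Thus $\gamma_\infty$ is taut for $G$, and so is a leaf of $\lambda$. By the definition of $\tau$ we get $a(t_j)-b(t_j)\to\tau_0$, proving the claim.

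Now repeat this argument at the other end of $\gamma_n$. Along a further subsequence, for each fixed $t$ we obtain $\lim_n\big(a_n(T_n)-a_n(T_n-t)\big)\le0$, and $\lim_n(a_n-b_n)(T_n-t)$ tends to $\tau_0$ as $t\to\infty$. Since $b_n$ is nonincreasing, for $2t\le T_n$ we have
\[
a_n(T_n-t)\le a_n(t)+(a_n-b_n)(T_n-t)-(a_n-b_n)(t).
\]
Letting $n\to\infty$ and then $t\to\infty$ gives $\limsup a_n(T_n)\le-\sigma\eta/2$. This contradicts $a_n(T_n)>0$.
\end{proof}

\subsection{Uniqueness of the limit}\label{subsec:unique}

\begin{proof}[Proof of Proposition \ref{prop:section}]
It is enough to show that at each $(Z,\ell)\in\cR\setminus\cR^\circ$, the family on $\cR^\circ$ has a strong limit with the stated properties. The extension by these limits is then continuous.

If $\ell=1$, then $Z=X$. Any uniform limit is a $1$-Lipschitz self-map homotopic to the identity, so it is the identity. The convergence is strong because $A\le E(F_{Z_n,\ell_n})\le\ell_n^2A$.

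Let $\ell>1$. By the Arzel\`a--Ascoli theorem and Lemma \ref{lem:structure}, we need only show that any two subsequential limits $F=\lim F_n$ and $F'$ coincide. Let $G^*$ be the tight map of Theorem \ref{thm:GK}(1). For $0<\theta<1$, let $G$ be the map lying a fraction $\theta$ of the way along the geodesic homotopy from $F'$ to $G^*$. By convexity of hyperbolic distance, $G$ satisfies the hypothesis of Lemma \ref{lem:persist}.

Apply Lemma \ref{lem:area} to $F_n$ and $G_n$, and discard the nonnegative contributions from outside $\Omega_\eta$. Lemma \ref{lem:structure} and Fatou's lemma give
\[
\int_{\Omega_\eta}J(k_G)+\ell^{-2}\int_{\Omega_\eta\setminus\Lambda}\Theta\big(d(\widetilde F,\widetilde G)\big)\,\omega_F\le\cA(F),
\]
where $\omega_F>0$ on $X\setminus\Lambda$. Let $\eta\to0$ and then $\theta\to0$. Since $\lambda$ has zero area and $G\to F'$ strongly,
\[
\cA(F')+\ell^{-2}\int_{X\setminus\Lambda}\Theta\big(d(\widetilde F,\widetilde F')\big)\,\omega_F\le\cA(F).
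\]
Exchanging $F$ and $F'$ shows that $\cA(F)=\cA(F')$. So the integral vanishes, and $F=F'$.
\end{proof}

\section{Contracting the space of homeomorphisms}\label{sec:contract}

We can now combine the flows of Section \ref{sec:flows} with the family of Section \ref{sec:harmonic}.

\begin{proof}[Proof of Theorem \ref{main:contract}]
For $f\in\cH_L(X,Y)$ and $1\le\ell\le L$, let $f=v_\ell\circ u_\ell$ be the straight factorization at level $\ell$, and let $Z_\ell$ be the intermediate surface. Since $u_\ell$ is $\ell$-Lipschitz, $(Z_\ell,\ell)\in\cR$. Define
\[
\Psi(f,\ell)=v_\ell\circ F_{Z_\ell,\ell}\in\cH_L(X,Y).
\]
Then $\Psi(f,1)=f$ and $\Psi(f,L)=F_{Y,L}$. By Propositions \ref{prop:limit} and \ref{prop:section}, $\Psi$ is continuous when its source has the $W^{1,2}$ topology and its target the uniform topology. This proves (1).

For $\ell>1$ we have $\|dF_{Z_\ell,\ell}\|<\ell$ almost everywhere. As $v_\ell$ is $(L/\ell)$-Lipschitz, $\|d\Psi(f,\ell)\|<L$ almost everywhere. So the set in (2) contains $F_{Y,L}$ and is preserved by $\Psi$. On this set, $v_\ell$ varies strongly continuously with $(f,\ell)$ by the last part of Proposition \ref{prop:limit}. The map $F_{Z_\ell,\ell}$ also varies strongly continuously, and its Jacobian is positive almost everywhere. By Lemma \ref{lem:strong}(2), $\Psi$ is a contraction in the $W^{1,2}$ topology. This proves (2).

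For (3) we modify the homotopy so that it stays in $\cR^\circ$. Given a diffeomorphism $f$ with $\|df\|<L$, put $L'=\frac12(L+\max\|df\|)\in(1,L)$. For $0\le s\le1$, let $v\circ u$ be the straight factorization of $(f,L')$ at level $\ell=(L')^s$, with intermediate surface $Z$. Then $(Z,\ell L/L')\in\cR^\circ$, and
\[
f_s=v\circ F_{Z,\ell L/L'}
\]
is a diffeomorphism with $\|df_s\|<L$. By Lemma \ref{lem:smoothflow} and Proposition \ref{prop:section}, it depends continuously on $(f,s)$ in the $C^\infty$ topology. Finally $f_0=f$ and $f_1=F_{Y,L}$.
\end{proof}

\end{document}
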